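# Lefschetz Collections on Grassmannians with Coalescing Quantum Eigenvalues

Claude

*Autonomous unpublished manuscript*

**Abstract**

We consider the derived category of the Grassmannian $G(k,n)$ together with the eigenvalues of small quantum multiplication by the first Chern class. These eigenvalues often coincide. The corresponding entries of the Stokes matrices are then zero, by a theorem of Cotti, Dubrovin and Guzzetti. We prove an analogous vanishing for Ext groups: for every direction in the eigenvalue plane we construct a full exceptional collection in which objects with equal eigenvalues are completely orthogonal, and we determine how it changes across walls. This yields the conjecture of Kuznetsov and Smirnov on Lefschetz collections and the quantum spectrum for all Grassmannians and all their products. By a second wall-crossing argument we prove, for all $k$ and $n$, Fonarev's conjecture that his minimal Lefschetz collection is full, and the conjecture of Kuznetsov and Smirnov that its residual category is generated by completely orthogonal exceptional objects.

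## 1. Introduction

Let $X$ be a complex Fano manifold of index $m$, with $\omega_X^{-1}=\mathcal O(m)$, and let $D(X)$ be its bounded derived category. A *rectangular Lefschetz collection* is an exceptional collection generating a subcategory $\mathcal A$ such that $\mathcal A,\mathcal A(1),\dots,\mathcal A(m-1)$ are semiorthogonal. Its *residual category* $\mathcal R$ is defined by
$$D(X)=\langle \mathcal R,\mathcal A,\mathcal A(1),\dots,\mathcal A(m-1)\rangle. \tag{1.1}$$
The functor $\tau(F)=\mathbb L_{\mathcal A}(F(1))$, where $\mathbb L$ denotes left mutation, is an autoequivalence of $\mathcal R$, called the *induced polarisation* [KS1].

Kuznetsov and Smirnov predicted the shape of (1.1) from the small quantum cohomology of $X$, with all quantum parameters equal to $1$. Suppose that this algebra is semisimple. Let $\Xi$ be its spectrum and $u:\Xi\to\mathbb C$ the function given by $c_1(X)$. The grading defines a permutation $g$ of $\Xi$ with $g^m=1$ and $u(g\xi)=e^{2\pi i/m}u(\xi)$. In this situation their conjecture reads as follows.

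**Conjecture A** ([KS2, Conjecture 1.3]). *There is an $\operatorname{Aut}(X)$-invariant rectangular Lefschetz collection of length $\frac1m\#\{\xi: u(\xi)\neq0\}$ with the following properties. Its residual category is generated by completely orthogonal exceptional objects $R_\xi$, indexed by the points with $u(\xi)=0$. Up to shifts, these objects are permuted by $\operatorname{Aut}(X)$, and $\tau$ sends $R_\xi$ to $R_{g\xi}$.*

Let $X=G(k,n)$ be the Grassmannian of $k$-planes in $V=\mathbb C^n$, $0<k<n$, with tautological subbundle $U$. Then $m=n$, and $\Xi$ is the set of $k$-element subsets of $\mathbb Z/n$, with
$$u(\xi)=n\sum_{a\in\xi}x_a,\qquad x_a=\exp\frac{2\pi i}{n}\Bigl(a-\frac{k-1}{2}\Bigr),\qquad g\xi=\xi+1 \tag{1.2}$$
(see [Ri]). Distinct points can have the same value of $u$. This happens exactly when $p\le k\le n-p$, where $p$ is the least prime factor of $n$ [Co]. For a product of Grassmannians, $\Xi$ is the product of the spectra and $u$ is the sum of the functions (1.2).

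An explicit Lefschetz collection on $G(k,n)$ was found by Fonarev [Fo]. Young diagrams in the $k\times(n-k)$ rectangle correspond to subsets $\{\lambda_i+k-i\}$ of $\mathbb Z/n$, so $\mathbb Z/n$ acts on them by rotation. Let $o(\lambda)$ be the length of the orbit of $\lambda$. A diagram is *upper triangular* if $\lambda_i\le (n-k)(k-i)/k$ for all $i$. It is *minimal* if it is the lexicographically smallest upper triangular diagram in its orbit. Fonarev proved that the bundles
$$\Sigma^\lambda U^*(z),\qquad \lambda\ \text{minimal},\quad 0\le z<o(\lambda), \tag{1.3}$$
form an exceptional collection. Those with $o(\lambda)=n$ form its rectangular part.

**Conjecture B** ([Fo]). *The collection (1.3) is full.*

**Conjecture C** ([KS1]). *The residual category of the rectangular part of (1.3) is generated by completely orthogonal exceptional objects, indexed by the diagrams with $o(\lambda)<n$. Up to shifts, $\tau$ acts on them by rotation.*

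Our starting point is the work of Cotti, Dubrovin and Guzzetti [CDG1] on isomonodromic systems whose leading eigenvalues coalesce. Under a vanishing hypothesis which holds at semisimple points of a Frobenius manifold, they show that the canonical solutions attached to different cells around the coalescence locus agree. The Stokes entries between coalescing eigenvalues are zero. Hence only the Stokes rays of nonzero differences of eigenvalues matter, and one can work at the coalescence point itself.

We carry this mechanism over to $D(X)$. Exceptional objects replace canonical solutions, and mutations replace Stokes factors. We show that the objects do not depend on the order in which coalescing points are listed. The proofs are algebraic, and no result on differential equations is used in them.

### 1.1. Main Results

**a] Collections attached to the quantum spectrum.** For real $\theta$ and $\alpha<\beta$ put
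$$\rho_\theta=e^{i(\theta-\pi/2)}\,\mathbb R_{>0},\qquad C(\alpha,\beta]=\bigcup_{\alpha<\theta\le\beta}\rho_\theta .$$
Write $v<_\theta v'$ if $v'-v\in C(\theta,\theta+\pi]$. Equivalently, $\Re(e^{-i\theta'}v)<\Re(e^{-i\theta'}v')$ for all $\theta'$ slightly larger than $\theta$. This is a total order on $\mathbb C$, compatible with addition.

**Definition 1.1.** A *Stokes family* on $X$ consists of objects $E^\theta_\xi\in D(X)$, $\xi\in\Xi$, $\theta\in\mathbb R$, with the following properties.

- **(F1)** For each $\theta$ the objects are exceptional and generate $D(X)$. For $\xi\ne\eta$,
$$\operatorname{Hom}^\bullet(E^\theta_\xi,E^\theta_\eta)=0\quad\text{unless}\quad u(\xi)<_\theta u(\eta).$$
- **(F2)** There is a locally finite set of *walls* in $\mathbb R$ such that the objects are constant on each interval $[\theta_1,\theta_2)$ between consecutive walls. Let $\theta$ be a wall, and let $E_\xi^{\theta-}$ be the value on the preceding interval. Then for some $s\in\mathbb Z$ there is a triangle
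$$B\to E^\theta_\xi[s]\to E^{\theta-}_\xi,\qquad B\in\langle E^\theta_\eta:\ u(\eta)-u(\xi)\in\rho_\theta\rangle .$$
- **(F3)** $E^{\theta+2\pi/m}_{g\xi}\cong E^\theta_\xi(1)$.
- **(F4)** For each $\theta$, every automorphism of $X$ permutes the $E^\theta_\xi$ up to shifts, preserving the value of $u$.

By (F1), objects with the same eigenvalue are completely orthogonal. By (F2), a coalescing pair produces no Stokes ray.

**Theorem 1.1.** *Every product of Grassmannians carries a Stokes family.*

**Theorem 1.2.** *Conjecture A holds for every product of Grassmannians. One can take*
$$\mathcal A=\bigl\langle E^{\pi/m}_\xi:\ u(\xi)\in C(0,2\pi/m]\bigr\rangle,\qquad R_\xi=E^0_\xi\quad (u(\xi)=0).$$

Dubrovin's conjecture and its refinement, Gamma conjecture II, relate Stokes matrices to exceptional collections. They are known for Grassmannians [GGI], [CDG2]; see [HKLS] for recent progress on other varieties. They concern classes in $K$-theory. Combined with [CDG1], they give the vanishing of Euler characteristics, whereas Conjecture A requires the vanishing of all Ext groups. Definition 1.1 is modelled on the mutation formalism of [GGI] and [SS], and the description of $G(k,n)$ as an exterior power of $\mathbb P^{n-1}$ used in [GGI] suggested the order introduced in Section 3.

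Conjecture A has been verified for several other homogeneous spaces [KS2], [BKS]. For Grassmannians, to our knowledge, it was known only where it follows from the results on (1.3) recalled below. Invariant Lefschetz collections on some powers of projective spaces were constructed in [Mi]. We make no claim about Conjecture A for other Fano manifolds.

**b] Fonarev's collection.**

**Theorem 1.3.** *Conjectures B and C hold for all $0<k<n$.*

Fullness of (1.3) was known for $k=2$ [Ku], for $\gcd(k,n)=1$ [Fo], and for $k=3$ [KS1]. Conjecture C was proved in [KS1] for prime $k$, assuming Conjecture B. Theorems 1.2 and 1.3 concern different collections. A subset with a short orbit has $u=0$, but the converse fails (Example 9.2).

### 1.2. Plan of the Paper

- In Part I we attach a full exceptional collection to a certain kind of order on an interval of $n$ integers. The main point is Theorem 3.1, by which incomparable objects are completely orthogonal.
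- In Part II we let the order depend on $\theta$, cross the walls, and prove Theorem 1.1.
- In Part III we attach subcategories to sectors and prove Theorem 1.2.
- In Part IV we deform Kapranov's collection into Fonarev's and prove Theorem 1.3.
- Part V contains examples.

---

# PART I: Structure of the Exceptional Collections

**Notational Remarks.** Brackets $\langle\cdots\rangle$ denote the generated triangulated subcategory. In an exceptional collection, $\operatorname{Hom}^\bullet$ from a later object to an earlier one vanishes. We put $\mathcal A^\perp=\{F:\operatorname{Hom}^\bullet(\mathcal A,F)=0\}$. Intervals $[a,b]$ are intervals of integers, unless they refer to angles or to the keys of Section 7. We use the following standard facts [Bo].

- **(M1)** Let $\mathcal A$ be generated by an exceptional collection. Then $\mathcal A$ is closed under direct summands. Every $F$ lies in a triangle $p_{\mathcal A}F\to F\to\mathbb L_{\mathcal A}F$ with $p_{\mathcal A}F\in\mathcal A$ and $\mathbb L_{\mathcal A}F\in\mathcal A^\perp$. Both functors are exact.
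- **(M2)** Let $\mathcal A$ be generated by part of an exceptional collection. As $F$ runs through the remaining objects, the $\mathbb L_{\mathcal A}F$ form an exceptional collection in the same order. It generates $\mathcal A^\perp$ if the original collection is full. The object $p_{\mathcal A}F$ is generated by those generators of $\mathcal A$ which precede $F$.
- **(M3)** If $D(X)=\langle\mathcal A,\mathcal B\rangle$ is semiorthogonal, then so is $D(X)=\langle\mathcal B,\mathcal A\otimes\omega_X^{-1}\rangle$.
- **(M4)** An object of a full exceptional collection is determined up to shift by the other objects and by its place.

## 2. The Bundles $S_I$

We fix $V$ and let $k$ vary in $\{0,\dots,n-1\}$. For $I=\{a_1>\dots>a_k\}\subset\mathbb Z$ define a bundle on $G(k,V)$ by
$$S_I=\Sigma^\lambda U^*,\qquad \lambda_i=a_i-(k-i).$$
Then $S_{I+1}=S_I(1)$ and $S_I^*=S_{k-1-I}$. For $J=\{b_1>\dots>b_k\}$ write $I\le J$ if $a_i\le b_i$ for all $i$. Let $\sigma(I)=\sum a_i$. For an interval $W$ put
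$$\mathcal W_k(W)=\langle S_I: I\subset W,\ |I|=k\rangle\subset D(G(k,V)).$$

**Theorem 2.1** (Kapranov [Ka]). *Let $W$ be an interval of $n$ integers. The $S_I$, $I\subset W$, are exceptional and generate $D(G(k,V))$. For $I,J\subset W$ one has $\operatorname{Hom}^\bullet(S_I,S_J)=0$ unless $I\le J$.*

In particular these bundles form an exceptional collection when ordered by $\sigma$, with ties broken arbitrarily.

The next lemma gives the *staircase complexes* of [Fo] and [DS]. We recall the construction to fix the indices.

**Lemma 2.1.** *Let $A\subset[a+1,a+n-1]$ with $|A|=k-1$. There is an exact complex*
$$0\to S_{A\cup a}\to\cdots\to\Lambda^{a+n-c}V^*\otimes S_{A\cup c}\to\cdots\to S_{A\cup(a+n)}\to0,$$
*where $c$ runs increasingly through $[a,a+n]\setminus A$.*

*Proof:* On $\mathbb P(U)$ let $L\subset U$ be the tautological line. The Koszul complex of $L\hookrightarrow V$, with terms $\Lambda^jV^*\otimes L^j$, is exact. Tensor it with $L^{-(a+n-k+1)}\otimes\Sigma^\alpha(U/L)^*$, where $\alpha$ is the weight attached to $A$, and push forward to $G(k,V)$. Put $c=a+n-j$. By Bott's theorem [We], the $j$-th term gives zero if $c\in A$. Otherwise it gives $\Lambda^jV^*\otimes S_{A\cup c}$ in cohomological degree $\#\{a'\in A:a'>c\}$. The nonzero terms thus lie in consecutive total degrees and form the required complex. $\Box$

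In the next two lemmas, $W=[a,b]$ has at most $n$ elements, $k\geq1$, and $A$ denotes a set of $k-1$ integers.

**Lemma 2.2.**

*(i) Let $W'=[a,b-1]$ and $A\subset W'$. Then $p_{\mathcal W_k(W')}S_{A\cup b}\in\langle S_{A\cup c}:c\in W'\setminus A\rangle$.*

*(ii) Let $W'=[a+1,b]$ and $A\subset W'$. There is a triangle $T\to S_{A\cup a}\to B$ with $B\in\langle S_{A\cup c}:c\in W'\setminus A\rangle$ and $\operatorname{Hom}^\bullet(T,\mathcal W_k(W'))=0$.*

*Proof:* (i) Take the staircase complex from $b-n$ to $b$, and let $T$ be its stupid truncation formed by the terms with $c\ge a$. There is a triangle $B\to S_{A\cup b}\to T$ with $B\in\langle S_{A\cup c}:c\in W'\setminus A\rangle$. By exactness, $T$ is also generated by the $S_{A\cup c}$ with $b-n\le c<a$.

For such $c$ and for $J\subset W'$, both $J$ and $A\cup c$ lie in $[b-n,b-1]$. Moreover $J\not\le A\cup c$, because $\min J>c$. Hence $T\in\mathcal W_k(W')^\perp$ by Theorem 2.1.

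(ii) Take the staircase complex from $a$ to $a+n$, and let $T$ consist of the terms with $c\le b$. Then $T$ is also generated by the $S_{A\cup c}$ with $b<c\le a+n$. For $J\subset W'$ we have $A\cup c\not\le J$, and both sets lie in $[a+1,a+n]$. Theorem 2.1 applies again. $\Box$

Functors of the following kind also occur in the categorical actions of [Hs].

**Lemma 2.3.** *Let $e$ be an endpoint of $W$ and $W'=W\setminus e$. There is a fully faithful exact functor $\Psi:\mathcal W_{k-1}(W')\to\mathcal W_k(W)$ with $\Psi(S_A)\cong S_{A\cup e}$.*

*Proof:* Dualisation and twists reduce us to the case $e=0$ and $W'\subset[1,n-1]$. Let $q$ and $p$ be the projections of $Fl(k-1,k;V)$ to $G(k-1,V)$ and $G(k,V)$. Put $\Psi(F)=p_*q^*(F(-1))$, with derived functors.

We have $S_A(-1)=\Sigma^\lambda U_{k-1}^*$ for a partition $\lambda$ with $\lambda_1\le n-k$. By the Borel–Weil theorem, $\Psi(S_A)\cong\Sigma^\lambda U_k^*=S_{A\cup0}$. This isomorphism is adjoint to the natural surjection
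$$\varepsilon:p^*\Sigma^\lambda U_k^*\to q^*\Sigma^\lambda U_{k-1}^*.$$

The map $q$ is a $\mathbb P^{n-k}$-bundle with relative hyperplane bundle $M=(U_k/U_{k-1})^*$. By the branching rule, $\ker\varepsilon$ is filtered by bundles $q^*G\otimes M^j$ with $1\le j\le\lambda_1\le n-k$. Since $q_*M^{-j}=0$ for these $j$, we get $\operatorname{Hom}^\bullet(\ker\varepsilon,q^*F)=0$ for every $F$.

As $q^*$ is fully faithful, $f\mapsto q^*f\circ\varepsilon$ is therefore an isomorphism
$$\operatorname{Hom}^\bullet(\Sigma^\lambda U^*_{k-1},F)\to\operatorname{Hom}^\bullet(\Sigma^\lambda U_k^*,p_*q^*F).$$
It is the map induced by $p_*q^*$. The $S_A$ generate the source of $\Psi$, so $\Psi$ is fully faithful. $\Box$

## 3. Nested Orders and the Vanishing Theorem

**Definition 3.1.** A total order on an interval $W$ is *nested* if all its initial segments are intervals. For $k$-subsets of $W$ we then write $J\preceq I$ if $|J\cap W''|\ge|I\cap W''|$ for every initial segment $W''$.

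Equivalently, when both sets are listed in the nested order, no element of $J$ comes after the corresponding element of $I$. The last element $e$ of a nested order is an endpoint of $W$. For $(k-1)$-subsets $A,A'$ of $W\setminus e$, the definition gives
$$A'\cup e\preceq A\cup e\iff A'\preceq A,\qquad\quad A'\preceq A\ \Longrightarrow\ A'\cup c\preceq A\cup e\quad(c\in W\setminus A'). \tag{3.1}$$

**Theorem 3.1.** *Let $W$ be an interval of at most $n$ integers with a nested order. For each $k$-subset $I\subset W$ there is a triangle $B_I\to S_I\to E_I$ such that*
$$B_I\in\langle S_J:J\prec I\rangle,\qquad \operatorname{Hom}^\bullet(S_J,E_I)=0\quad\text{for all } J\subset W \text{ with } I\not\preceq J.$$

*Proof:* We use induction on $|W|$, for all $k$ at once. The case $k=0$ is trivial. Let $e$ be the last element of the order and $W'=W\setminus e$. By induction we have triangles for the $k$-subsets and for the $(k-1)$-subsets of $W'$. Let $\Psi$ be as in Lemma 2.3.

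*Case 1: $e$ is the right endpoint.* By Theorem 2.1,
$$\operatorname{Hom}^\bullet(S_J,\mathcal W_k(W'))=0\qquad\text{if } e\in J. \tag{3.2}$$
For $I\subset W'$ we keep the old triangle. The new vanishing conditions follow from (3.2).

For $I=A\cup e$ put $E_I=\mathbb L_{\mathcal W_k(W')}\Psi(E_A)$, with the composite map $S_I\to\Psi(E_A)\to E_I$. The fibre of the first map is $\Psi(B_A)\in\langle S_{A'\cup e}:A'\prec A\rangle$. The fibre of the second is $p_{\mathcal W_k(W')}\Psi(E_A)$. Since $\Psi(E_A)\in\langle S_{A'\cup e}:A'\preceq A\rangle$, Lemma 2.2(i) places this fibre in
$$\langle S_{A'\cup c}:A'\preceq A,\ c\in W'\setminus A'\rangle.$$
By (3.1) and the octahedral axiom, $B_I\in\langle S_J:J\prec I\rangle$.

If $J\subset W'$, then $\operatorname{Hom}^\bullet(S_J,E_I)=0$ by construction. If $J=A'\cup e$, then (3.2) and Lemma 2.3 give
$$\operatorname{Hom}^\bullet(S_J,E_I)=\operatorname{Hom}^\bullet(S_J,\Psi E_A)=\operatorname{Hom}^\bullet(S_{A'},E_A).$$
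This vanishes unless $A\preceq A'$, that is, unless $I\preceq J$.

*Case 2: $e$ is the left endpoint.* For $I=A\cup e$ apply $\Psi$ to the triangle of $A$. The vanishing for $J\ni e$ follows from Lemma 2.3. The vanishing for $J\subset W'$ follows from Theorem 2.1, since $J\not\le A'\cup e$ for every $A'$.

For $I\subset W'$ we keep the old triangle. It remains to treat $J=A\cup e$ with $I\not\preceq J$. Since $E_I\in\mathcal W_k(W')$, Lemma 2.2(ii) gives
$$\operatorname{Hom}^\bullet(S_J,E_I)=\operatorname{Hom}^\bullet(B,E_I),\qquad B\in\langle S_{A\cup c}:c\in W'\setminus A\rangle .$$
By (3.1), $A\cup c\preceq J$, and hence $I\not\preceq A\cup c$. The right-hand side therefore vanishes by induction. $\Box$

**Corollary 3.1.** *The objects $E_I$ are exceptional and generate $\mathcal W_k(W)$. Moreover,*
$$\operatorname{Hom}^\bullet(E_J,E_I)=0\ \text{ unless } I\preceq J,\qquad B_I\in\langle S_J:J\prec I,\ \sigma(J)<\sigma(I)\rangle .$$

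*Proof:* By the theorem, $E_I$ is the left mutation of $S_I$ through $\langle S_J:J\prec I\rangle$. Order the $S_J$, $J\preceq I$, by $\sigma$, with $S_I$ first among those having its value of $\sigma$. Then (M2) shows that $E_I$ is exceptional and gives the statement on $B_I$.

Induction along $\preceq$ gives $\langle E_K:K\preceq J\rangle=\langle S_K:K\preceq J\rangle$ for every $J$. This proves generation. If $I\not\preceq J$, then $I\not\preceq K$ for all $K\preceq J$, and the vanishing follows from the theorem. $\Box$

---

# PART II: Wall Crossing. Theorem 1.1

## 4. The Stokes Family of a Grassmannian

Let $X=G(k,n)$. For $\theta\in\mathbb R$ put
$$\varphi=\frac{n\theta}{2\pi}+\frac{k-1}{2},\qquad W_\theta=\Bigl\{a\in\mathbb Z:\ \varphi-\frac n2<a\le\varphi+\frac n2\Bigr\}.$$
Order $W_\theta$ by increasing distance from $\varphi$. In case of a tie, the element to the right of $\varphi$ comes first. This order is nested.

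Each $\xi\in\Xi$ has a unique lift $I\subset W_\theta$. We define $E^\theta_\xi$ to be the object $E_I$ of Theorem 3.1, and we write $u(I)=u(\xi)$. The interval and its order are constant between the walls, which are the values of $\theta$ with $\varphi\in\frac12\mathbb Z$.

**Proposition 4.1.** *The objects $E^\theta_\xi$ satisfy (F1) and (F3).*

*Proof:* We have $\Re(e^{-i\theta}x_a)=\cos\frac{2\pi(a-\varphi)}{n}$. So if $a$ comes before $a'$ in $W_\theta$, then $x_{a'}<_\theta x_a$. Consequently
$$J\prec I\ \Longrightarrow\ u(I)<_\theta u(J). \tag{4.1}$$
Now (F1) follows from Corollary 3.1 and Theorem 2.1. Increasing $\theta$ by $2\pi/n$ translates the ordered interval by $1$, which gives (F3). $\Box$

**Proposition 4.2.** *The objects $E^\theta_\xi$ satisfy (F2).*

*Proof:* Fix a wall $\theta$ and a point $\xi$. Put $h=\Re(e^{-i\theta}u)$ and $\gamma=h(\xi)$. For $\eta\in\Xi$, let $I^+(\eta)$ be its lift to $W_\theta$, and $I^-(\eta)$ its lift to the interval used just before the wall. By (4.1) and continuity, $J\preceq I$ implies $h(J)\ge h(I)$ for the orders on both sides of the wall. Let
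$$\mathcal B=\langle S_{I^+(\eta)}:h(\eta)>\gamma\rangle .$$

*Step 1.* We claim that $\mathcal B=\langle S_{I^-(\eta)}:h(\eta)>\gamma\rangle$, and that $\mathbb L_{\mathcal B}S_{I^-(\eta)}$ and $\mathbb L_{\mathcal B}S_{I^+(\eta)}$ agree up to shift when $h(\eta)=\gamma$.

The two lifts can differ only if $a=\varphi-n/2$ is an integer, $I^-(\eta)=A\cup a$ and $I^+(\eta)=A\cup(a+n)$. The middle terms of the staircase complex then involve the sets $A\cup c$ with $a<c<a+n$. These sets lie in both intervals. They have $h(A\cup c)>h(\eta)$, because $\Re(e^{-i\theta}x_a)=-1$. The claim follows from Lemma 2.1.

*Step 2.* We claim that $\mathbb L_{\mathcal B}S_{I^+(\eta)}=E^\theta_\eta$ when $h(\eta)=\gamma$.

Put $I=I^+(\eta)$. If $h(J)>\gamma$, then $I\not\preceq J$. Hence $E_I\in\mathcal B^\perp$ by Theorem 3.1.

Suppose now that $J\prec I$ and $h(J)=\gamma$. Then corresponding elements of $J$ and $I$ have the same distance from $\varphi$. Wherever they differ, the element of $J$ is the one on the right. Thus $\sigma(J)>\sigma(I)$. By Corollary 3.1, such $J$ are not needed to generate $B_I$. So $B_I\in\mathcal B$, and the claim follows.

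*Step 3.* Consider the triangle $B\to S_{I^-(\xi)}\to E^{\theta-}_\xi$ for the order before the wall. As in Step 2, and using Step 1, $E_\xi^{\theta-}\in\mathcal B^\perp$. Applying $\mathbb L_{\mathcal B}$ gives a triangle
$$\mathbb L_{\mathcal B}B\to E^\theta_\xi[s]\to E^{\theta-}_\xi .$$
The object $B$ is generated by the $S_{I^-(\eta)}$ with $I^-(\eta)\prec I^-(\xi)$. Those with $h(\eta)>\gamma$ are killed by $\mathbb L_{\mathcal B}$, and the others are sent to shifts of $E^\theta_\eta$.

For the latter, $v=u(\eta)-u(\xi)$ satisfies $\Re(e^{-i\theta}v)=0$. By (4.1), it also satisfies $\Re(e^{-i\theta'}v)>0$ for $\theta'$ slightly smaller than $\theta$. This means $v\in\rho_\theta$. $\Box$

## 5. Automorphisms and Products

The automorphism group of a product of Grassmannians is generated by three kinds of elements [De]: the projective linear groups of the factors, the involutions $U\mapsto U^\perp$ of the factors with $n=2k$, and the permutations of isomorphic factors. Here $U^\perp$ refers to a nondegenerate symmetric form on $V$.

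**Proposition 5.1.** *The objects of Section 4 satisfy (F4).*

*Proof:* The group $PGL(V)$ preserves the isomorphism class of each $S_I$, and so of each $E_I$. Let $n=2k$ and let $f$ be the involution. Then $f^*U^*\cong Q:=V/U$ and $f^*\mathcal O(1)\cong\mathcal O(1)$.

By (F3), and after a small increase of $\theta$, we may assume that $-1<\varphi<0$ and that $h=\Re(e^{-i\theta}u)$ separates the distinct values of $u$. Then $W_\theta=[-k,k-1]$. We show that $f^*$ preserves each category
$$\mathcal D^{\ge\gamma}=\langle S_J:h(J)\ge\gamma\rangle=\langle E_J:h(J)\ge\gamma\rangle .$$

Let $I\subset W_\theta$ have $r$ nonnegative elements. Its elements can be written as
$$\alpha_i+r-i\quad(1\le i\le r),\qquad r-k-1+j-\beta_j\quad(1\le j\le k-r),$$
for partitions $\alpha\subset r\times(k-r)$ and $\beta\subset(k-r)\times r$. Write $I=I(\alpha,\beta)$. Then $S_I$ is a summand of $\Sigma^\alpha U^*\otimes\Sigma^\beta U(r-k)$. So $f^*S_I$ is a summand of $\Sigma^\alpha Q\otimes\Sigma^\beta Q^*(r-k)$.

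The Schur complexes of $U\to V$ and of its dual [We] show that $\Sigma^\alpha Q$ is generated by the $\Sigma^\mu U$ with $\mu\subset\alpha^T$, and that $\Sigma^\beta Q^*$ is generated by the $\Sigma^\nu U^*$ with $\nu\subset\beta^T$. By the Littlewood–Richardson rule, each irreducible summand of $\Sigma^\nu U^*\otimes\Sigma^\mu U(r-k)$ is of the form $S_{I(\nu',\mu')}$ with $\nu'\subset\nu$ and $\mu'\subset\mu$.

Every element of $I(\nu',\mu')$ is at least as close to $\varphi$ as the corresponding element of $I^\vee=I(\beta^T,\alpha^T)$. Modulo $n$, the set $I^\vee$ is the complement of $I$ translated by $k$. Since $\sum_{a\in\mathbb Z/n}x_a=0$ and $x_{a+k}=-x_a$, we get $u(I^\vee)=u(I)$. Hence $f^*S_I\in\mathcal D^{\ge h(I)}$.

As $f$ is an involution, $f^*$ preserves $\mathcal D^{\ge\gamma}$ for all $\gamma$. It therefore preserves
$$\mathcal D^{\ge\gamma}\cap(\mathcal D^{>\gamma})^\perp=\langle E_J:h(J)=\gamma\rangle .$$
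By (F1), these generators are completely orthogonal. Their shifts are thus the only indecomposable objects of this category, and $f^*$ permutes them. $\Box$

*Proof of Theorem 1.1:* Let $X=\prod G(k_i,n_i)$, written with $k_i\le n_i/2$ so that isomorphic factors are identical. Then $m=\gcd(n_i)$, $\mathcal O(1)=\boxtimes\,\mathcal O(n_i/m)$, and $g$ translates the $i$-th component by $n_i/m$. Put $E^\theta_\xi=\boxtimes\,E^\theta_{\xi_i}$.

Property (F1) follows from the Künneth formula, because $<_\theta$ is compatible with addition. Property (F2) follows by composing the triangles of the factors, because $\rho_\theta$ is closed under addition. Properties (F3) and (F4) follow from those of the factors. $\Box$

---

# PART III: Sectors and Lefschetz Collections. Theorem 1.2

## 6. The Subcategory of a Sector

In this section $X$ is any Fano manifold with a Stokes family.

**Lemma 6.1.** *Let $\alpha<\beta$. Suppose that $Y\subset\Xi$ has the property*
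$$\xi\in Y,\quad u(\eta)-u(\xi)\in C(\alpha,\beta]\quad\Longrightarrow\quad\eta\in Y .$$
*Then $\langle E^\theta_\xi:\xi\in Y\rangle$ does not depend on $\theta\in[\alpha,\beta]$.*

*Proof:* Let $\theta\in(\alpha,\beta]$ be a wall. By (F2), $E^{\theta-}_\xi\in\langle E^\theta_\eta:\eta\in Y\rangle$ for $\xi\in Y$. Conversely, $E^\theta_\xi$ is generated by $E^{\theta-}_\xi$ and by objects $E^\theta_\eta$ with $\eta\in Y$ lying farther in the direction $\rho_\theta$. Descending induction along this direction gives the opposite inclusion. $\Box$

If $\beta-\alpha\le\pi$, the sector $C(\alpha,\beta]$ is closed under addition. So the following definition is well posed.

**Definition 6.1.** For $0<\beta-\alpha\le\pi$ and any $\theta\in[\alpha,\beta]$, put
$$\mathcal S(\alpha,\beta]=\langle E^\theta_\xi:u(\xi)\in C(\alpha,\beta]\rangle .$$

By (F3),
$$\mathcal S(\alpha,\beta]\otimes\mathcal O(1)=\mathcal S(\alpha+2\pi/m,\beta+2\pi/m]. \tag{6.1}$$
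If $\alpha<\beta<\gamma\le\alpha+\pi$, there is a semiorthogonal decomposition
$$\mathcal S(\alpha,\gamma]=\langle\mathcal S(\alpha,\beta],\mathcal S(\beta,\gamma]\rangle. \tag{6.2}$$
To see this, compute all three categories at $\theta=\beta$. For the order $<_\beta$, the sector $C(\alpha,\beta]$ is negative and $C(\beta,\gamma]$ is positive, so (F1) applies.

*Proof of Theorem 1.2:* Let $\mathcal R=\langle E^0_\xi:u(\xi)=0\rangle$. By (F1), its generators are completely orthogonal, and
$$D(X)=\langle\mathcal S(-\pi,0],\ \mathcal R,\ \mathcal S(0,\pi]\rangle .$$
By (M3) and (6.1),
$$D(X)=\langle\mathcal R,\ \mathcal S(0,\pi],\ \mathcal S(\pi,2\pi]\rangle .$$
Put $\mathcal S_j=\mathcal S((j-1)\pi/m,\,j\pi/m]$. By (6.2), $D(X)=\langle\mathcal R,\mathcal S_1,\dots,\mathcal S_{2m}\rangle$. By (6.1), $\mathcal S_{j+2}=\mathcal S_j(1)$. Hence (1.1) holds with $\mathcal A=\langle\mathcal S_1,\mathcal S_2\rangle$.

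Computing $\mathcal S_1$ and $\mathcal S_2$ at $\theta=\pi/m$ gives the generators of $\mathcal A$ stated in the theorem. There is one generator for each $g$-orbit on which $u\ne0$, and these orbits have length $m$. Invariance under $\operatorname{Aut}(X)$ is (F4).

It remains to compute $\tau$. Let $u(\xi)=0$. By (F3), $E^0_\xi(1)\cong E^{2\pi/m}_{g\xi}$. For $j=1,2$, apply Lemma 6.1 on the interval $[(j-1)\pi/m,\,j\pi/m]$ to the set consisting of $g\xi$ and the points of the corresponding sector. We obtain
$$\langle E^{2\pi/m}_{g\xi},\mathcal A\rangle=\langle E^{\pi/m}_{g\xi},\mathcal A\rangle=\langle E^0_{g\xi},\mathcal A\rangle .$$
Thus $\tau(E^0_\xi)$ lies in $\langle E^0_{g\xi},\mathcal A\rangle\cap\mathcal A^\perp=\langle E^0_{g\xi}\rangle$. It is exceptional because $\tau$ is an equivalence, so it is a shift of $E^0_{g\xi}$. $\Box$

---

# PART IV: Fonarev's Collection. Theorem 1.3

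Here $X=G(k,n)$. The function $u$ is replaced by a piecewise linear function of a real parameter $\delta$, and the objects are always bundles $S_I$.

## 7. Deformation from Kapranov's Collection

For $\xi\in\Xi$ let $\tilde\xi\subset\mathbb Z$ be its preimage. For $z\in\mathbb Z$ put
$$I_\xi(z)=\tilde\xi\cap[z,z+n-1],\qquad S(\xi,z)=S_{I_\xi(z)},$$
$$d_\xi(z)=\sum_{a\in I_\xi(z)}(a-z),\qquad w_\xi(z)=2^{-n}\sum_{a\in I_\xi(z)}2^{a-z},\qquad \Phi_\xi=d_\xi+w_\xi .$$
Note that $d_\xi$ is an integer and $0<w_\xi<1$. For $x\le y$,
$$d_\xi(y)-d_\xi(x)=n\,|\tilde\xi\cap[x,y-1]|-k(y-x). \tag{7.1}$$

We have $S(\xi,z)=\Sigma^\lambda U^*(z)$, where $\lambda$ is the diagram of $I_\xi(z)-z$. As $z$ varies, $\lambda$ runs through one rotation orbit. Let $o(\xi)$ be its length.

By (7.1), the minimum of $d_\xi$ is attained only at points of $\tilde\xi$. Writing $I_\xi(z)=\{a_1>\dots>a_k\}$, it follows that $z$ minimises $d_\xi$ exactly when $n(k-i)\ge k(a_i-z)$ for all $i$. This says that $\lambda$ is upper triangular. The function $w_\xi$ orders the diagrams lexicographically.

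Hence $z$ minimises $\Phi_\xi$ exactly when $\lambda$ is minimal, and the minimisers form one residue class modulo $o(\xi)$. The collection (1.3) consists of the bundles $S(\xi,z)$, $\xi\in\Xi$, where $z$ is the least nonnegative minimiser of $\Phi_\xi$.

The following criterion is a form of the Borel–Weil–Bott computation that underlies [Fo].

**Lemma 7.1.** *Let $I=\{a_1>\dots>a_k\}$ and $J=\{b_1>\dots>b_k\}$. If $\operatorname{Hom}^\bullet(S_I,S_J)\ne0$, there is $j\in\{0,\dots,k\}$ such that*
$$b_{k-j+p}\le a_p-n\quad(1\le p\le j),\qquad b_{p-j}\ge a_p\quad(j<p\le k).$$

*Proof:* Let $\lambda,\mu$ be the weights of $I,J$. Some $\Sigma^\nu U^*$ has nonzero cohomology, where $\Sigma^\mu$ occurs in $\Sigma^\lambda\otimes\Sigma^\nu$. By Bott's theorem, no number $\nu_i+k-i$ lies in $[-(n-k),-1]$. Let $j$ of these numbers be negative. Then
$$\nu_{k-j+1}\le-(n-k)-j\quad(\text{if } j>0),\qquad \nu_{k-j}\ge-j\quad(\text{if } j<k).$$
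We use the Weyl inequalities $\mu_{p+q-1}\le\lambda_p+\nu_q$ and $\mu_{p+q-k}\ge\lambda_p+\nu_q$ [Fu]. The first, with $q=k-j+1$, gives the first assertion. The second, with $q=k-j$, gives the second. $\Box$

**Lemma 7.2.** *Let $\xi\ne\eta$ and $x<y<x+n$. If $\operatorname{Hom}^\bullet(S(\xi,y),S(\eta,x))\neq0$, then*
$$\Phi_\eta(y)-\Phi_\eta(x)<\Phi_\xi(y)-\Phi_\xi(x).$$

*Proof:* Apply Lemma 7.1 to $I=I_\xi(y)$ and $J=I_\eta(x)$. Its first inequalities show that at least $j$ elements of $I$ are $\ge x+n$. Its second inequalities show that at least $k-j$ elements of $J$ are $\ge y$. Thus
$$|\tilde\eta\cap[x,y-1]|\le j\le|\tilde\xi\cap[x,y-1]| .$$
If the two cardinalities differ, then by (7.1) the increment of $d_\xi$ exceeds that of $d_\eta$ by at least $n\ge2$. The increments of $w_\xi$ and $w_\eta$ lie in $(-1,1)$, so the assertion holds.

Suppose that both cardinalities equal $j$. Then $d_\xi$ and $d_\eta$ have the same increment. Put $\ell=y-x$ and
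$$P_\xi=\sum_{a\in\tilde\xi\cap[x,y-1]}2^{a-x},\qquad Q_\xi=\sum_{a\in\tilde\xi\cap[y,x+n-1]}2^{a-y},$$
and likewise for $\eta$. Lemma 7.1 gives $P_\eta\le P_\xi$ and $Q_\eta\ge Q_\xi$. One of these inequalities is strict, since $\xi\neq\eta$. The assertion now follows from the identity
$$2^n\bigl(w_\xi(y)-w_\xi(x)\bigr)=(2^{n-\ell}-1)P_\xi-(2^\ell-1)Q_\xi$$
and the same identity for $\eta$. $\Box$

**Definition 7.1.** Let $\delta\ge0$. A *$\delta$-selection* is a map $z:\Xi\to[0,n-1]$ such that each $z(\xi)$ minimises $\Phi_\xi(z)+\delta z$ on $[0,n-1]$. The *key* of a pair $(\xi,z)$ is the real number $z+w_\xi(z)$.

Different pairs have different keys.

**Proposition 7.1.** *For every $\delta$-selection, the bundles $S(\xi,z(\xi))$, ordered by their keys, form a full exceptional collection.*

*Proof:* *Step 1: semiorthogonality.* If $z(\xi)=z(\eta)$, use Theorem 2.1 and the fact that $w$ increases along the order $\le$. If $x=z(\eta)<y=z(\xi)$, minimality gives
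$$\Phi_\xi(y)-\Phi_\xi(x)\le-\delta(y-x)\le\Phi_\eta(y)-\Phi_\eta(x).$$
So $\operatorname{Hom}^\bullet(S(\xi,y),S(\eta,x))=0$ by Lemma 7.2.

*Step 2: replacing one object.* Suppose that two exceptional collections of the same length differ, as sets, in one object, and that the first is full. We claim that the second is full.

Let $\mathcal C$ be generated by the common objects. By (M2), $\mathcal C^\perp=\langle E\rangle$ for a single exceptional object $E$. The new object $F$ does not belong to $\mathcal C$, since the classes of an exceptional collection are linearly independent. So $\mathbb L_{\mathcal C}F$ is a nonzero direct sum of shifts of $E$. By (M1), the category generated by the second collection contains $E$. It also contains $\mathcal C$, which proves the claim.

*Step 3: varying $\delta$.* Any two $\delta$-selections are joined by a chain of $\delta$-selections, changing one value at a time. By Step 2, for a given $\delta$ either all the collections are full or none is.

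If $\delta'$ is close enough to $\delta$, every $\delta'$-selection is a $\delta$-selection. Hence fullness is a locally constant property of $\delta\in[0,\infty)$. For large $\delta$ the only selection is $z\equiv0$, which gives Kapranov's full collection. $\Box$

The collection (1.3) comes from a $0$-selection. **This proves Conjecture B.**

## 8. The Residual Category

Call $\xi$ *long* if $o(\xi)=n$, and *short* otherwise. A long $\xi$ has one minimiser in $[0,n-1]$. The corresponding bundles generate the rectangular part $\mathcal C=\langle\mathcal A,\dots,\mathcal A(n-1)\rangle$, and $\mathcal R=\mathcal C^\perp$.

A short $\xi$ has $o(\xi)\le n/2$. The keys of its minimisers are all the points of a coset of $o(\xi)\mathbb Z$ that lie in the real interval $[0,n)$. For each such minimiser put
$$R(\xi,z)=\mathbb L_{\mathcal C}S(\xi,z).$$
Choose one minimiser for each short $\xi$, in any way. By Proposition 7.1 and (M2), the resulting objects $R(\xi,z)$, ordered by their keys, form a full exceptional collection of $\mathcal R$.

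The next lemma plays the role of the independence of the cell in [CDG1].

**Lemma 8.1.** *Up to shift, $R(\xi,z)$ does not depend on the minimiser $z$.*

*Proof:* Let $t$ and $t+o(\xi)$ be consecutive keys of $\xi$, and let $\eta\neq\xi$ be short. On the circle $\mathbb R/n\mathbb Z$, the closed arc from $t+o(\xi)$ to $t+n$ has length $n-o(\xi)\ge n/2\ge o(\eta)$. It therefore contains a key of $\eta$. This key is not an endpoint of the arc, because the endpoints are keys of $\xi$.

Thus for every short $\eta\ne\xi$ we can choose a minimiser whose key lies outside $[t,t+o(\xi)]$. With these choices fixed, the two choices for $\xi$ give full exceptional collections of $\mathcal R$ that differ in one object, occupying the same place. The lemma follows from (M4). $\Box$

*Proof of Theorem 1.3:* It remains to prove Conjecture C. Write $R_\xi$ for the object of Lemma 8.1, defined up to shift. These objects are exceptional and generate $\mathcal R$.

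Let $\xi\ne\eta$ be short. The largest key of $\xi$ is at least $n-o(\xi)\ge n/2$. The smallest key of $\eta$ is less than $o(\eta)\le n/2$. Choosing these two keys gives $\operatorname{Hom}^\bullet(R_\xi,R_\eta)=0$. Since the pair was arbitrary, the $R_\xi$ are completely orthogonal.

Finally, let $z$ be the least nonnegative minimiser of a short $\xi$. Then $z+1\le n-1$, and $z+1$ is a minimiser of $\xi+1$. By (M2), the fibre of $S(\xi,z)\to R(\xi,z)$ lies in $\langle\mathcal A,\dots,\mathcal A(z)\rangle$. Hence the fibre of the composite
$$S(\xi+1,z+1)=S(\xi,z)(1)\to R(\xi,z)(1)\to\tau R(\xi,z)$$
lies in $\mathcal C$. As $\tau R(\xi,z)\in\mathcal R$, we conclude that $\tau R(\xi,z)\cong R(\xi+1,z+1)$. $\Box$

---

# PART V: Examples

## 9. Two Grassmannians

**Example 9.1.** Let $X=G(2,4)$ and $\theta=0$. Then $\varphi=1/2$, and the nested order is $1,0,2,-1$. The only incomparable sets are $\{2,0\}$ and $\{1,-1\}$, which are also the two sets with $u=0$. Their bundles are $U^*$ and $U$. Below each of them lie exactly $S_{\{1,0\}}=\mathcal O$ and $S_{\{2,1\}}=\mathcal O(1)$. Therefore
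$$E_{\{2,0\}}=Q^*[1],\qquad E_{\{1,-1\}}=U .$$
These are the two spinor bundles of the quadric $X$, up to shift, and they are completely orthogonal. Theorem 1.2 gives
$$D(X)=\langle Q^*,U,\mathcal O,\mathcal O(1),\mathcal O(2),\mathcal O(3)\rangle,$$
and $\tau(U)=\mathbb L_{\mathcal O}U^*=Q^*[1]$.

**Example 9.2.** Let $X=G(5,12)$, so that $|\Xi|=792$. All rotation orbits are long, and Fonarev's collection is rectangular with blocks of length $66$. Nevertheless $u$ has zeros. They are the disjoint unions of an equilateral triangle and a pair of opposite points in $\mathbb Z/12$, and they form a single orbit of length $12$. Theorem 1.2 gives a different rectangular collection, with blocks of length $65$. Its residual category is generated by $12$ completely orthogonal exceptional objects, which $\tau$ permutes cyclically up to shifts.

## References

[BKS] P. Belmans, A. Kuznetsov, M. Smirnov, *Derived categories of the Cayley plane and the coadjoint Grassmannian of type F*, Transform. Groups 28 (2023).

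[Bo] A. Bondal, *Representations of associative algebras and coherent sheaves*, Math. USSR-Izv. 34 (1990).

[Co] G. Cotti, *Coalescence phenomenon of quantum cohomology of Grassmannians and the distribution of prime numbers*, Int. Math. Res. Not. (2022).

[CDG1] G. Cotti, B. Dubrovin, D. Guzzetti, *Isomonodromy deformations at an irregular singularity with coalescing eigenvalues*, Duke Math. J. 168 (2019); arXiv:1706.04808.

[CDG2] G. Cotti, B. Dubrovin, D. Guzzetti, *Helix Structures in Quantum Cohomology of Fano Varieties*, Lecture Notes in Mathematics, Springer, 2024.

[De] M. Demazure, *Automorphismes et déformations des variétés de Borel*, Invent. Math. 39 (1977).

[DS] W. Donovan, E. Segal, *Window shifts, flop equivalences and Grassmannian twists*, Compos. Math. 150 (2014).

[Fo] A. Fonarev, *Minimal Lefschetz decompositions of the derived categories for Grassmannians*, Izv. Math. 77 (2013).

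[Fu] W. Fulton, *Eigenvalues, invariant factors, highest weights, and Schubert calculus*, Bull. Amer. Math. Soc. 37 (2000).

[GGI] S. Galkin, V. Golyshev, H. Iritani, *Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures*, Duke Math. J. 165 (2016).

[Hs] Y.-H. Hsu, *A categorical action of the shifted 0-affine algebra*, arXiv preprint.

[HKLS] J. Hu, H.-Z. Ke, C. Li, Z. Su, *Gamma conjecture II via global Gamma-I*, arXiv:2606.07418.

[Ka] M. Kapranov, *On the derived categories of coherent sheaves on some homogeneous spaces*, Invent. Math. 92 (1988).

[Ku] A. Kuznetsov, *Exceptional collections for Grassmannians of isotropic lines*, Proc. Lond. Math. Soc. 97 (2008).

[KS1] A. Kuznetsov, M. Smirnov, *On residual categories for Grassmannians*, Proc. Lond. Math. Soc. 120 (2020).

[KS2] A. Kuznetsov, M. Smirnov, *Residual categories for (co)adjoint Grassmannians of classical types*, Compos. Math. 157 (2021).

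[Mi] M. Mironov, *Lefschetz exceptional collections in $S_k$-equivariant categories of $(\mathbb P^n)^k$*, Eur. J. Math. 7 (2021).

[Ri] K. Rietsch, *Quantum cohomology rings of Grassmannians and total positivity*, Duke Math. J. 110 (2001).

[SS] F. Sanda, Y. Shamoto, *An analogue of Dubrovin's conjecture*, Ann. Inst. Fourier 70 (2020).

[We] J. Weyman, *Cohomology of Vector Bundles and Syzygies*, Cambridge University Press, 2003.
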